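\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\YY}{\mathcal Y}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\GG}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bH}{\mathbf H}
\newcommand{\bU}{\mathbf U}
\newcommand{\bn}{\mathbf n}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\dnu}{\,\frac{d\nu}{\nu}}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
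\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Skew mean curvature flow]{Local well-posedness of the skew mean curvature flow for large nontrapping data at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q55; Secondary: 53E10.}
\keywords{Skew mean curvature flow, local well-posedness, critical regularity, large data}

\begin{document}

\begin{abstract}
The skew mean curvature flow is a quasilinear Schr\"odinger evolution for $d$ dimensional submanifolds of $\R^{d+2}$. Huang and Tataru proved that it is locally well-posed when the second fundamental form lies in $H^s$ with $s>\frac d2$, first for small and then for large data. The results in the literature below this exponent require smallness. We prove local well-posedness for nontrapping data of arbitrary size for all $s\geq \frac d2-1$ when $d\geq3$, including the scale invariant endpoint, and for $s>\frac13$ when $d=2$. The proof uses a gauge defined by parallel transport along a family of regularized solutions, and a local energy estimate for large metrics which need not be Lipschitz.
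\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The skew mean curvature flow (SMCF) moves a submanifold of codimension two with velocity equal to its mean curvature vector turned by a right angle. It is a quasilinear Schr\"odinger equation for the second fundamental form $\la$.

Huang and Tataru \cite{HT2} proved that this flow is locally well-posed in all dimensions $d\geq2$ if $\la$ is small in $H^s$ with $s>\frac d2$, which is one derivative above scaling. Their theorem has since been extended in two separate directions: to large data at the same regularity, and to lower regularity for small data.

In this article we treat large data and low regularity together. Under a nontrapping condition on the initial metric we reach the critical Sobolev space in every dimension $d\geq3$.

\subsection{The (SMCF) equations}
Let $F:[0,T]\times\R^d\to\R^{d+2}$ be a family of immersions, with induced metric $g_{jk}=\pa_jF\cdot\pa_kF$ and mean curvature vector $\bH$. Let $J$ be the positive rotation by $\pi/2$ in the normal plane. The initial value problem is
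\begin{equation}\label{smcf}
(\pa_tF)^\perp=J\bH,\qquad F(0)=F_0 .
\end{equation}
It is invariant under time dependent reparametrizations, and the initial condition is understood up to such a reparametrization.

For $d=1$ this is the vortex filament equation. In higher dimension it describes vortex membranes in ideal fluids and in superfluids \cite{Je,Kh}. Smooth compact solutions were constructed by Song--Sun \cite{SS} and Song \cite{So}.

The low regularity theory begins with the small data results \cite{HT1,HT2} for $s>\frac d2$. In \cite{HT3} Huang and Tataru removed the smallness assumption in the same range, with no nontrapping condition. For small data, Huang--Li--Tataru \cite{HLT} obtained global solutions when $d\geq4$. Shao--Zhang--Zhou \cite{SZZ1}, extending their work with Lai for $d\geq 5$, proved global well-posedness for small $\la\in\dot B^{d/2-1}_{2,1}$ when $d\geq3$. For $d=2$, Zhang--Zhou \cite{ZZ} proved small data a priori bounds for all $s>0$. Shao--Zhang--Zhou \cite{SZZ2} then showed that the small data problem is well-posed for $s_c\leq s<\frac12$, where $s_c=(\sqrt{89}-7)/10\approx0.243$, and ill-posed for $0<s<s_c$. They list the large data case as an open question.

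\subsection{Gauge choices for (SMCF)}
To estimate solutions one has to choose coordinates and a frame in the normal bundle. The low regularity works quoted above do so by solving elliptic or parabolic equations. Our gauge is defined by ordinary differential equations instead. We regularize the data at frequency $\mu$ and let $F^\mu$ be the corresponding exact solution. We then require that, as $\mu$ varies,
\begin{enumerate}
\item each point moves in the normal direction;
\item the normal frame is transported in parallel.
\end{enumerate}
The normal velocity $U^\mu$ of this family solves the linearized equation, and serves as a Littlewood--Paley piece of the solution. The metric and the connection are integrals in $\mu$ of pointwise products of $U^\mu$, $\la^\mu$ and their derivatives.

Families of regularized solutions are used in \cite{ITp,HT3} to construct rough solutions. The idea of fixing a gauge by transport along a smoothing parameter comes from Tao's caloric gauge \cite{Tao}.

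\subsection{Scaling and function spaces}
The flow is invariant under $F\mapsto\tau F(\tau^{-2}t,\tau^{-1}x)$, and the critical space for $\la$ is $\dot H^{\frac d2-1}$. For $\Lambda>1$ we denote by $\DD^s_\Lambda$ the set of Lipschitz maps $F_0:\R^d\to\R^{d+2}$ such that
\[
\pa^2F_0\in H^s,\qquad \|g\|_{L^\infty}<\Lambda,\qquad \|g^{-1}\|_{L^\infty}<\Lambda .
\]
We set $\DD_\Lambda^\infty=\bigcap_s\DD_\Lambda^s$, and we measure differences of such maps in $H^{s+2}$.

At the critical regularity the tangent plane need not be continuous, so geodesics need a definition. Proposition~\ref{p:data} associates to each $F_*\in\DD_\Lambda^{d/2-1}$ a bi-Lipschitz change of coordinates. In the new coordinates the metric $g_*$ is continuous, and $\pa g_*$ has a representative which is locally integrable along every regular $C^1$ curve.

\begin{defn}\label{d:nt}
A \emph{geodesic} of $F_*$ is a locally absolutely continuous solution on $[0,\infty)$ of
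\[
\frac{dx^j}{dt}=2g_*^{jk}(x)\xi_k,\qquad \frac{d\xi_l}{dt}=-\pa_lg_*^{jk}(x)\xi_j\xi_k,\qquad \xi(0)\neq0 .
\]
We say that $F_*$ is \emph{nontrapping} if $|x(t)|\to\infty$ along every geodesic.
\end{defn}

Geodesics need not be determined by their initial values. For $s>\frac d2$ the change of coordinates is $C^2$ and Definition~\ref{d:nt} is the usual one. Small data are always nontrapping. See Remark~\ref{r:nt} for both facts.

\subsection{The main result}

\begin{thm}[Large data local well-posedness in dimensions $d\geq3$]\label{t:main}
Let $d\geq3$ and $s_d=\frac d2-1$. Let $F_*\in\DD^{s_d}_\Lambda$ be nontrapping. Then there are $T,\eta>0$ and a map $F_0\mapsto F$, defined on
\[
\UU=\{F_0\in\DD_\Lambda^{s_d}:\ \|F_0-F_*\|_{H^{s_d+2}}<\eta\},
\]
with the following properties.
\begin{enumerate}
\item[(i)] Existence. $F-F_0\in C([0,T];H^{s_d+2})$ and $\pa_tF\in C([0,T];L^2)$. The metric of $F$ is continuous and uniformly comparable to $I_d$. The equation \eqref{smcf} holds almost everywhere, and $F(0)$ is a bi-Lipschitz reparametrization of $F_0$.
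\item[(ii)] Higher regularity. If $F_0\in\DD_\Lambda^s$ with $s\geq s_d$, then $F-F_0\in C([0,T];H^{s+2})$. If $F_0\in\DD_\Lambda^\infty$, then $F$ is the unique regular solution.
\item[(iii)] Continuous dependence. For each $s\geq s_d$, convergence of data in $\UU\cap\DD_\Lambda^s$ in $H^{s+2}$ implies convergence of the solutions in $C([0,T];H^{s+2})$. The set $\UU\cap\DD_\Lambda^\infty$ is dense, so rough solutions are the unique limits of regular ones.
\item[(iv)] Weak Lipschitz bound. If $F_0\in\UU\cap\DD_\Lambda^\infty$, every normal vector field $U$ which solves the equation linearized at $F$ satisfies $\|U\|_{L^\infty L^2}\leq C\|U(0)\|_{L^2}$, with $C$ independent of $F_0$.
\end{enumerate}
\end{thm}

In two dimensions we need some room above scaling.

\begin{thm}[Large data local well-posedness in dimension $d=2$]\label{t:two}
Theorem~\ref{t:main} also holds for $d=2$, with any fixed $s_d\in(\frac13,1]$.
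\end{thm}

The exponent in Theorem~\ref{t:main} cannot be lowered, because (iv) then fails near the plane $\iota(x)=(x,0)$.

\begin{prop}\label{p:sharp}
Let $d\geq3$, $0\leq s<\frac d2-1$ and $\Lambda>1$. For all $T,\eta,C>0$ there is $F_0\in\DD_\Lambda^\infty$ with $\|F_0-\iota\|_{H^{s+2}}<\eta$ whose regular solution exists up to some time $t_0\leq T$ and carries a linearized solution with $\|U(t_0)\|_{L^2}>C\|U(0)\|_{L^2}$.
\end{prop}

We add some comments on these results.
\begin{itemize}
\item For $d\geq3$ we gain a full derivative over \cite{HT2,HT3}, and include the endpoint. Unlike in \cite{SZZ1}, the data may be large and no $\ell^1$ summability in frequency is needed, but the solutions are only local in time.
\item The data of \cite{HT2} have small $\pa^2F_0\in H^s$ in harmonic coordinates, so they are nontrapping. Our proof uses a compactness argument and gives no explicit value of $T$.
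\item One would like to have Theorem~\ref{t:main} for all data and all $d\geq2$. For $d=2$ this is false by \cite{SZZ2}, and we leave the range $s_c\leq s\leq\frac13$ open for large data. For $d\geq3$ we do not know whether nontrapping can be dropped. Even for the semilinear cubic equation on a general compact manifold, the Strichartz estimates of \cite{BGT} close only for $s>\frac{d-1}2$.
\end{itemize}

\begin{ex}[Large graphs with a discontinuous tangent plane]
Let $F_*=(x,u(x))$, where $u:\R^d\to\R^2$ is a radial Schwartz function of any size. The metric is $d\varrho^2+r(\varrho)^2g_{\mathbb S^{d-1}}$ with $r'\geq c>0$. The function $\int_0^\varrho r$ has Hessian $r'g$, so $F_*$ is nontrapping. For $d\geq3$ we may add to $u_1$ a small multiple of $x_1\sin\log\log|x|^{-1}$, cut off to a small ball around the origin. The resulting datum is covered by Theorem~\ref{t:main}, and it is neither small nor $C^1$.
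\end{ex}

Nontrapping is the standard hypothesis for general quasilinear Schr\"odinger equations with large data, see Kenig--Ponce--Vega \cite{KPV} and Marzuola--Metcalfe--Tataru \cite{MMT}. Those works require much more regularity. For general cubic equations with small data, Ifrim--Tataru \cite{IT} come to within half a derivative of scaling.

\subsection{An overview of the paper}
Section~\ref{s:gauge} contains the equations and the gauge, and Section~\ref{s:spaces} the notations. In Section~\ref{s:data} we construct the coordinates for the initial data.

In Section~\ref{s:led} we prove local energy decay for perturbations of $g_*$. The argument is by contradiction with defect measures \cite{Ge}, in the manner of Burq \cite{Bu}; see \cite{BDL} for such arguments with $C^1$ metrics. Here the Hamilton vector field is unbounded. It is, however, integrable against the defect measure, and this allows us to use Ambrosio's superposition principle.

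Section~\ref{s:bil} contains bilinear estimates. They are derived from the mass and momentum identities, by the interaction Morawetz method of \cite{CKSTT,PV} in the quasilinear form introduced in \cite{IT}. For (SMCF), related arguments appear in \cite{ZZ,SZZ2}, and the exponent $\frac13$ already occurs in \cite{SZZ2}.

In Section~\ref{s:unif} we combine these estimates to bound the regularized solutions uniformly. Section~\ref{s:limit} completes the proof of the two theorems, and Section~\ref{s:sharp} proves Proposition~\ref{p:sharp}.

\section{The differentiated equations and the gauge choice}\label{s:gauge}

\subsection{The equation for the second fundamental form}
Let $\bn_1$, $\bn_2=J\bn_1$ be an orthonormal normal frame, and set
\[
m=\bn_1+i\bn_2,\qquad \la_{jk}=\pa_j\pa_kF\cdot m,\qquad A_j=\pa_j\bn_1\cdot\bn_2,\qquad B=\pa_t\bn_1\cdot\bn_2 .
\]
A normal vector $\bU$ is represented by the complex number $U=\bU\cdot m$. The structure equations are
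\begin{equation}\label{struct}
\pa_j\pa_kF=\Gamma^l_{jk}\pa_lF+\Re(\la_{jk}\bar m),\qquad (\pa_j+iA_j)m=-\la_j^k\pa_kF .
\end{equation}
We write the flow as $\pa_tF=J\bH+V^j\pa_jF$. On tensors with values in the normal bundle, $\nabla$ includes the term $iA$, and
\[
\Delta_g=\nabla^j\nabla_j,\qquad D_t=\pa_t-\operatorname{Lie}_V+i(B-V^jA_j).
\]
The symbol $*$ denotes universal linear combinations of contractions, with complex conjugates allowed. We need only the schematic form of the equations derived in \cite[Section 2]{HT2}:
\begin{equation}\label{basic}
\begin{gathered}
\operatorname{Riem}=\la*\la,\qquad dA=\la*\la,\qquad \pa_tg=\operatorname{Lie}_Vg+\la*\la,\\
\pa_tA-dB=\la*\nabla\la+\la*\la*V,\qquad (iD_t+\Delta_g)\la=\la*\la*\la .
\end{gathered}
\end{equation}

\subsection{Normal families}
A dot denotes $\mu\pa_\mu$. A family of framed immersions $F^\mu$ is \emph{normal} if $\bU=\dot F$ is a normal vector field and $\dot\bn_1\cdot\bn_2=0$.

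\begin{lemma}
Every normal family satisfies
\begin{equation}\label{var1}
\dot g_{jk}=-2\Re(\la_{jk}\bar U),\qquad \dot\la=\nabla^2U+\la*\la*U,\qquad \dot A=\la*\nabla U .
\end{equation}
If it consists of solutions of \eqref{smcf}, then also
\begin{equation}\label{var2}
\dot V=\la*\nabla U+\nabla\la*U,\qquad \dot B=\nabla U*\nabla\la+\nabla U*\la*V,
\end{equation}
and $U$ solves the linearized equation $(iD_t+\Delta_g)U=\la*\la*U$.
\end{lemma}

\begin{proof}
Differentiating $m\cdot\pa_jF=0$ gives $\dot m=-\nabla^jU\,\pa_jF$. Together with \eqref{struct} this yields \eqref{var1}. Next, $\dot B=\pa_t\bn_1\cdot\dot\bn_2-\dot\bn_1\cdot\pa_t\bn_2$ and $\pa_tm\cdot\pa_jF=-i\nabla_j\operatorname{tr}\la-\la_{jk}V^k$, which gives the formula for $\dot B$.

Finally, let $Y=J\bH$ and differentiate the flow:
\[
\pa_t\bU-V^j\pa_j\bU=\dot Y+\dot V^j\pa_jF .
\]
The tangential part of this identity is $g_{jk}\dot V^k=Y\cdot\pa_j\bU-\bU\cdot\pa_jY$. Its normal part is $D_tU=i\mu\pa_\mu\operatorname{tr}\la$.
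\end{proof}

Commuting with $\nabla$, and summing over $a+b+c=k$, we obtain
\begin{align}
(iD_t+\Delta_g)\nabla^k\la&=\textstyle\sum\nabla^a\la*\nabla^b\la*\nabla^c\la,\label{eq-la}\\
(iD_t+\Delta_g)\nabla^kU&=\textstyle\sum\nabla^a\la*\nabla^b\la*\nabla^cU,\label{eq-U}\\
\mu\pa_\mu\nabla^k\la&=\nabla^{k+2}U+\textstyle\sum\nabla^a\la*\nabla^b\la*\nabla^cU.\label{eq-dot}
\end{align}
Hamilton's inequality $\|\nabla^jh\|_{L^{2k/j}}\les\|h\|_{L^\infty}^{1-j/k}\|\nabla^kh\|_{L^2}^{j/k}$ for tensors \cite[Section 12]{Ham} has a constant independent of the metric. It gives the energy estimates
\begin{equation}\label{energy}
\begin{aligned}
\tfrac d{dt}\|\nabla^k\la\|_{L^2}&\les\|\la\|_{L^\infty}^2\|\nabla^k\la\|_{L^2},\\
\tfrac d{dt}\|\nabla^kU\|_{L^2}&\les\|\la\|_{L^\infty}^2\|\nabla^kU\|_{L^2}+\|\la\|_{L^\infty}\|U\|_{L^\infty}\|\nabla^k\la\|_{L^2},
\end{aligned}
\end{equation}
where the last term is absent for $k=0$.

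\subsection{Regular solutions and the good gauge}
An immersion is \emph{regular} if $g$ is uniformly comparable to $I_d$, $\pa F\in C_b^\infty$, and $\nabla^k\la\in L^2$ for all $k$. A solution is regular if these bounds hold uniformly in time and $\pa_tF\in C_tH^k$ for all $k$.

We use \cite[Theorems 1.2 and 1.3]{HT3}. Let $k>\frac d2+5$ be an integer. Consider a smooth immersion with $g$ comparable to $I_d$, $\la\in H^k$, bounded Ricci curvature, and a lower bound for the volume of unit balls. Then it generates a unique smooth solution with $\la$ bounded in $H^k$, on a time interval which depends only on these bounds.

Combined with \eqref{basic} and \eqref{energy}, this has the following consequence. A regular immersion generates a regular solution with $V=0$, unique up to reparametrization, which continues as long as $\|\la\|_{L^\infty}$ stays bounded.

\begin{prop}[The good gauge]\label{p:family}
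Let $G^\mu$, $\mu_0\leq\mu\leq\bar\mu$, be regular immersions such that $G^\mu-G^{\mu_0}\in C^1_\mu H^k$ for all $k$. Fix a frame for $G^{\mu_0}$ with $A\in C_b^\infty$. Assume that the corresponding regular solutions exist on $[0,T]$, with $\la$ uniformly bounded. Then they can be parametrized and framed as a normal family $F^\mu$ with
\begin{equation}\label{gauge}
F^{\mu_0}(0)=G^{\mu_0},\qquad V^{\mu_0}=B^{\mu_0}=0,
\end{equation}
and $F^\mu-F^{\mu_0}\in C^1_\mu C^k_tH^k$ for all $k$. Among families with the same $G^{\mu_0}$ and a common bound for $\la$, $F^\mu$ depends continuously on $G^\mu$ in these topologies.
\end{prop}

\begin{proof}
By \eqref{energy}, all the norms $\|\nabla^k\la\|_{L^2}$ are uniformly bounded. Fix $\mu'$. For $\mu$ near $\mu'$, write the solution with parameter $\mu$ as the graph of a normal field $w$ over the solution with parameter $\mu'$. One can express $\nabla^2w$ through $w$, $\nabla w$ and the two second fundamental forms. Hence $w$ is bounded in every $H^k$ as long as it is small in $L^2\cap C^1$. It solves
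\[
(iD_t+\Delta_g)w=\la*\la*w+Q(t,x,w,\nabla w,\nabla^2w),
\]
where $Q$ is smooth and vanishes to second order at $w=0$.

For large $k$ we have $\|Q\|_{L^2}\les\|w\|_{H^k}^2\les\|w\|_{L^2}\|w\|_{H^{2k}}$. Gronwall's inequality gives $\|w\|_{L^2}\les|\mu-\mu'|$, and interpolation gives $\|w\|_{H^k}\les|\mu-\mu'|^{3/4}$ for all $k$. Thus the graph representation persists on $[0,T]$, and $\|Q\|_{H^k}\les|\mu-\mu'|^{3/2}$.

The linearized equation is well-posed in each $H^k$. So $w/(\mu-\mu')$ converges in $C_tH^k$ to one of its solutions. The same estimates show that the submanifolds and these normal velocities depend continuously on $\mu$ and on the initial family. Time derivatives are obtained from the equations.

It remains to start from the solution which satisfies \eqref{gauge}, to follow the orthogonal trajectories of the family at each time, and to transport the frame along them. In the graph charts these are ordinary differential equations in $\mu$, whose coefficients are continuous in $\mu$ with values in $C_t^kH^k$.
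\end{proof}

\section{Function spaces and notations}\label{s:spaces}

We take $s_d$ as in Theorems~\ref{t:main} and \ref{t:two}. Until Section~\ref{s:sharp}, implicit constants may depend on $F_*$, $\Lambda$, $s_d$ and the order of differentiation. Unless otherwise indicated, norms and integrals of functions of $(t,x)$ are taken over $[0,T]\times\R^d$.

Fix a smooth radial $\varphi$ which equals $1$ for $|\xi|\leq1$ and $0$ for $|\xi|\geq2$, and let $P_{<\mu}=\varphi(D/\mu)$. The letters $N,M$ denote dyadic integers. We set $u_1=P_{<1}u$ and $u_N=(P_{<N}-P_{<N/2})u$ for $N\geq2$. We write $M\approx N$ if $2^{-5}\leq M/N\leq2^5$.

Let $w^y=w(\cdot+y)$. We denote by
\[
\TT w=\int w^y\,d\pi(y),\qquad \LL(w_1,w_2)=\int w_1^{y_1}w_2^{y_2}\,d\pi(y_1,y_2)
\]
averages with respect to probability measures, which may change at each occurrence. For example, $|\pa u_N|\les N\TT|u_N|$, and $|h-P_{<N}h|\les N^{-j}\TT|\pa^jh|$ for $j=1,2$.

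Let $\phi_\mu(x)=\mu^d(1+\mu|x|)^{-d-1}$. A function $w\geq0$ is \emph{$\mu$-slow} if $w(x)\les w(y)$ whenever $|x-y|\leq\mu^{-1}$. Any function $\phi_\mu*|h|$ is $\mu$-slow. Following Haj\l asz \cite{Haj}, we call $W$ a \emph{gradient majorant} of a smooth function $h$ if
\[
|\pa h|\les W,\qquad |h(x)-h(y)|\les|x-y|\,(W(x)+W(y)).
\]
By treating $|x-y|\leq\mu^{-1}$ and $|x-y|>\mu^{-1}$ separately we see that
\begin{equation}\label{maj}
\text{if $w$ is $\mu$-slow and $\mu|h|+|\pa h|\les w$, then $w$ is a gradient majorant of $h$.}
\end{equation}

Waves at frequency $N$ are measured in the local energy norm
\[
\|z\|_{X_N}^2=\|z\|_{L^\infty L^2}^2+N\sup_{x_0,\,r>0}\frac1r\int_0^T\!\!\int_{B_r(x_0)}|z|^2\,dx\,dt .
\]
If $z$ has frequencies $\les N$, the one dimensional Bernstein inequality gives
\begin{equation}\label{lowN}
\|z\|_{X_N}\les(1+NT^{1/2})\|z\|_{L^\infty L^2}.
\end{equation}
For Borel functions of $x$ we use the dual quantity
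\[
\|w\|_{\YY}=\sup\Big\{\int|w|\,d\mm:\ \mm\geq0,\ \ \mm(B_r(x_0))\leq r\ \text{ for all balls}\Big\}.
\]
It is invariant under translations, and up to a constant under bi-Lipschitz maps. Both $\|w\|_\YY$ and $\|w^2\|_\YY^{1/2}$ obey Minkowski's inequality. Moreover $\jx^{-2}\in\YY$, and
\begin{equation}\label{Y}
\|\phi_\mu*w\|_\YY\les\mu^{d-1}\|w\|_{L^1},\qquad N\int|w||z|^2\leq\|w\|_\YY\|z\|_{X_N}^2 .
\end{equation}
Let $\YY_0$ be the closure of $C_c^\infty$ in $\YY$. By \eqref{Y}, it contains every continuous function which is dominated by an integrable $\mu$-slow function.

Finally, for $F_0\in\DD_\Lambda^s$ and $\mu>0$ we define the frequency envelope $c_\mu[F_0,s]$ by
\[
c_\mu[F_0,s]^2=\int\min\Big(\frac\mu{|\xi|},\frac{|\xi|}\mu\Big)^{1/5}\langle\xi\rangle^{2s}|\widehat{\pa^2F_0}|^2\,d\xi .
\]
It satisfies $c_\mu\leq\max(\mu/\nu,\nu/\mu)^{1/10}c_\nu$. Its norm in $L^2(d\mu/\mu)$ is a constant multiple of $\|\pa^2F_0\|_{H^s}$.

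\section{The initial data}\label{s:data}

\subsection{Adapted coordinates}
In this subsection $c_\mu=c_\mu[F_*,\frac d2-1]$.

\begin{prop}\label{p:data}
Let $d\geq 2$ and $F_*\in\DD_\Lambda^{d/2-1}$. There are $\mu_1\geq1$, uniformly bi-Lipschitz diffeomorphisms $\Phi^\mu$ and frames such that $F_*^\mu=(P_{<\mu}F_*)\circ\Phi^\mu$, $\mu\geq\mu_1$, is a normal family of regular immersions with the following properties.
\begin{enumerate}
\item[a)] $|\pa^{j+1}\Phi^\mu|+|\pa^jg_*^\mu|+\mu^{-1}|\pa^jA_*^\mu|\les\mu^j$ for $j\geq0$.
\item[b)] There are $\mu$-slow functions $q_\mu\in L^2$ such that $|\nabla^k\la_*^\mu|\les\mu^kq_\mu$ and
\begin{equation}\label{q}
\|q_\mu\|_{L^\infty}\les c_\mu\mu,\qquad\|q_\mu^2\|_\YY\les c_\mu^2\mu .
\end{equation}
\item[c)] As $\mu\to\infty$, $\Phi^\mu\to\Phi_*$ and $g_*^\mu\to g_*$ uniformly, where $g_*$ is the metric of $F_*\circ\Phi_*$. The metrics $g_*^\mu$ have a common gradient majorant $W_*\in\YY$. The derivatives $\pa g_*^\mu$ converge wherever $W_*<\infty$. Their limit $\pa g_*$, extended by zero, lies in $\YY_0$, and
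\[
\|g_*^\mu-g_*\|_{L^\infty}+\|\pa g_*^\mu-\pa g_*\|_\YY\les\int_\mu^\infty c_\nu^2\dnu .
\]
\item[d)] $|A_*^\mu|\les W_*+\jx^{1-d}*\omega$ for some $0\leq\omega\in L^1$. For each fixed $\mu$,
\[
|\pa g_*^\mu|^2+|\pa^2g_*^\mu|+|A_*^\mu|^2+|\pa A_*^\mu|\in\YY\cap L^\infty .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: The regularizations.} Let $G^\mu=P_{<\mu}F_*$ for all $\mu>0$. Let $\mathcal K_\Lambda$ be the set of $(d+2)\times d$ matrices $\mathsf E$ with $\Lambda^{-1}\leq\mathsf E^T\mathsf E\leq\Lambda$. Poincar\'e's inequality on the balls $B_{2^j/\mu}(x)$ gives
\begin{equation}\label{vmo}
\operatorname{dist}(\pa G^\mu(x),\mathcal K_\Lambda)\les\mu^{-1}\phi_\mu*|\pa^2F_*|(x)\les\|\pa^2F_*\|_{L^d}.
\end{equation}
We have $H^{d/2-1}\subset L^d$, and $C_c$ is dense in $L^d$. So the middle expression tends to zero as $(\mu,x)$ leaves compact subsets of $(0,\infty)\times\R^d$. Hence $\pa G^\mu\in\mathcal K_{2\Lambda}$ outside a compact set $\mathcal B\subset(\mu_1^{-1},\mu_1)\times\R^d$.

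Set $q_\mu^0=\phi_\mu*(|\pa^2G^\mu|+\mu^2|\dot G^\mu|)$. If $\mathcal B\neq\emptyset$, add $\phi_1$ to it for $\mu_1^{-1}\leq\mu\leq\mu_1$. By frequency localization,
\begin{equation}\label{Gq}
|\pa^{j+2}G^\mu|+\mu^2|\pa^j\dot G^\mu|\les\mu^jq^0_\mu .
\end{equation}
The dyadic piece of $\pa^2F_*$ at frequency $\nu$ has $L^2$ norm $\les c_\nu\nu^{1-d/2}$. By Bernstein's inequality it is bounded by $c_\nu\nu$, and by \eqref{Y} its square has $\YY$ norm $\les c_\nu^2\nu$. Summing over $\nu\les\mu$ gives \eqref{q} for $q_\mu^0$.

\emph{Step 2: The coordinates.} Let $\Theta$ be a smooth compactly supported function which equals $(\mathsf E^T\mathsf E)^{-1}\mathsf E^T$ on $\mathcal K_{2\Lambda}$. Set
\begin{equation}\label{Xmu}
X^\mu=-\Theta(\pa G^\mu)\dot G^\mu,\qquad \bU=\dot G^\mu+X^\mu\cdot\pa G^\mu .
\end{equation}
Then $|\pa^jX^\mu|+|\pa^j\bU|\les\mu^{j-2}q_\mu^0$, and $\bU$ is normal outside $\mathcal B$. Let $\Phi^{\mu,\nu}$ solve $\dot\Phi=X^\mu\circ\Phi$ with $\Phi^{\nu,\nu}=\operatorname{id}$.

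The $\mu\pa_\mu$ derivative of the metric of $G^\mu\circ\Phi^{\mu,\nu}$ is the pullback of the tensor $\mathsf k_{ab}=\pa_aG^\mu\cdot\pa_b\bU+\pa_bG^\mu\cdot\pa_a\bU$. Outside $\mathcal B$ this equals $-2\pa_a\pa_bG^\mu\cdot\bU$, while on $\mathcal B$ we have $q^0_\mu\gtrsim1$. Therefore
\begin{equation}\label{kmu}
|\pa^j\mathsf k|\les\mu^{j-2}(q_\mu^0)^2 .
\end{equation}
In particular $|\mathsf k|\les c_\mu^2$, which is integrable in $d\mu/\mu$. On each of $(0,\mu_1^{-1}]$ and $[\mu_1,\infty)$ the metric of $G^\mu$ is comparable to $I_d$, so the pulled back metric changes by a bounded factor. Thus the flow is uniformly bi-Lipschitz there. On $[\mu_1^{-1},\mu_1]$ the same follows from Gronwall's inequality.

For $j\geq1$ and $\mu\geq\nu$, induction on $j$ gives
\[
\mu\pa_\mu\pa^{j+1}\Phi=(\pa X^\mu\circ\Phi)\,\pa^{j+1}\Phi+O(\mu^j).
\]
The fundamental matrix of this equation is bounded, so $|\pa^{j+1}\Phi^{\mu,\nu}|\les\mu^j$. Choose $x_\nu$ with $\Phi^{1,\nu}(x_\nu)=0$. By the Arzel\`a--Ascoli theorem, $\Phi^{\mu,\nu}(\cdot+x_\nu)$ converges along a sequence $\nu\to0$. The limit $\Phi^\mu$, $\mu>0$, solves the same equation and obeys the same bounds.

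\emph{Step 3: The metric.} Let $q_\mu=q_\mu^0\circ\Phi^\mu$. Then b) follows from \eqref{Gq}. By \eqref{kmu}, $|\pa^j\dot g_*^\mu|\les\mu^{j-2}q_\mu^2$ for all $\mu>0$. Also $|\pa^jg_*^\mu|\les\mu^j$, which tends to zero with $\mu$ if $j\geq1$. Integrating from $\mu=0$ and using \eqref{maj} and \eqref{q}, we obtain c) and the claims on $g_*^\mu$ in d), with
\[
W_*=\int_0^\infty\nu^{-1}q_\nu^2\dnu .
\]
The maps $\Phi^\mu$ converge because $|X^\mu|\les\mu^{-1}$.

\emph{Step 4: The frame.} At $\mu=\mu_1$ the curvature $dA=\la*\la$ and its derivatives are $O(\omega)$, where $\omega=q_{\mu_1}^2$. The normal bundle over $\R^d$ is trivial, and every primitive of its curvature is the connection form of some frame. We choose $A_k=\Delta^{-1}\pa_j(dA)_{jk}$, with the flat Laplacian. Then $|A|\les\jx^{1-d}*\omega$, and $|\pa^jA|\les\jx^{-d}*\omega$ for $j\geq1$. In particular $|A|^2+|\pa A|\les\jx^{-2}*\omega\in\YY$.

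We transport this frame to $\mu>\mu_1$. By \eqref{var1}, $|\pa^j\dot A_*^\mu|\les\mu^{j-1}q_\mu^2$, and integration gives the remaining claims.
\end{proof}

\begin{rem}\label{r:nt}
If $F_*\in\DD_\Lambda^s$ with $s>\frac d2$, then $\|X^\mu\|_{C^2}\les\mu^{d/2-s}$ for $\mu\geq1$. So $\Phi_*$ is a $C^2$ diffeomorphism and $g_*^\mu\to g_*$ in $C^1$. Hence Definition~\ref{d:nt} gives the usual geodesics.

Suppose instead that $\|\pa^2F_*\|_{H^{d/2-1}}\leq\ep$, with $\ep$ small in terms of $d$ and $\Lambda$. Then $\mathcal B=\emptyset$ by \eqref{vmo}, and $\|W_*\|_\YY\leq C(d,\Lambda)\ep^2$. Consider a geodesic with $|\xi(0)|=1$. As long as $\xi$ stays close to $\xi(0)$, the function $x\cdot\xi(0)$ increases at a rate comparable to $1$. The image of $dt$ then gives mass $\les r$ to balls of radius $r$, so $\int|d\xi|\les\ep^2$. Thus $\xi$ stays close to $\xi(0)$ forever, and $F_*$ is nontrapping.
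\end{rem}

\subsection{The regularized data}\label{ss:reg}
Let $\ep>0$ be small. Choose $\mu_0\geq\mu_1$ so large that $\int_{\mu_0}^\infty c_\nu[F_*,s_d]^2\frac{d\nu}\nu\leq\ep^2$, and that the middle term of \eqref{vmo} is at most $\ep$ for $\mu\geq\mu_0$. Let $\eta=\ep\mu_0^{-s_d-2}$. Implicit constants will not depend on $\ep$ or $\mu_0$. Constants which do are denoted by $C_0$.

For $F_0\in\UU$ and $\mu\geq\mu_0$ we now define
\begin{equation}\label{Gmu}
G^\mu=P_{<\mu}F_0-\chi(\mu/\mu_0)P_{<\mu}(F_0-F_*),\qquad c^s_\mu=c_\mu[F_0,s]+\ep(\mu_0/\mu)^{1/10},
\end{equation}
where $\chi$ is smooth, $\chi(1)=1$, and $\chi=0$ on $[2,\infty)$. Note that $G^{\mu_0}=P_{<\mu_0}F_*$ does not depend on $F_0$. From now on $c_\mu=c_\mu^{s_d}$, so that $\int_{\mu_0}^\infty c_\nu^2\frac{d\nu}\nu\les\ep^2$.

\begin{lemma}\label{l:init}
We have $G^\mu\in\DD_{2\Lambda}^\infty$. Suppose that $F_0\in\DD_\Lambda^s$ with $s\geq s_d$. Then the second fundamental form of $G^\mu$ and the normal part $U^\mu$ of $\dot G^\mu$ satisfy
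\begin{equation}\label{init}
\|\nabla^kU^\mu\|_{L^2}\les c_\mu^s\mu^{k-2-s}\quad(k\geq0),\qquad \|\nabla^k\la^\mu\|_{L^2}\les c_\mu^s\mu^{k-s}\quad(k\geq s+1).
\end{equation}
For $s>s_d$ the constants may depend on $\mu_0$.
\end{lemma}

\begin{proof}
The second term of $G^\mu$ is present only for $\mu\leq2\mu_0$. It has frequencies $\les\mu_0$ and $L^2$ norm $\les\eta$, so its gradient is $O(\ep)$. The first claim now follows from \eqref{vmo} applied to $F_0$.

By Bernstein's inequality, $|\pa^{j+1}G^\mu|\les\mu^j$, and \eqref{init} holds for $\pa^k\dot G^\mu$ and $\pa^{k+2}G^\mu$. This gives the bound for $U^\mu$. The tensor $\nabla^k\la^\mu$ is a sum of products of derivatives of $\pa G^\mu$ of total order $k+1$, with bounded coefficients. So the Gagliardo--Nirenberg inequality gives $\|\nabla^k\la^\mu\|_{L^2}\les\|\pa^{k+2}G^\mu\|_{L^2}$.
\end{proof}

The inequalities which define $\DD_\Lambda^s$ are strict. Hence \eqref{vmo} also shows that $P_{<\mu}F_0\in\UU\cap\DD_\Lambda^\infty$ for large $\mu$. This is the density asserted in Theorem~\ref{t:main}(iii).

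\section{Local energy decay}\label{s:led}

In this section and the next, $g$ and $g_*$ denote the matrices with upper indices. Proposition~\ref{p:data}c) holds for these as well. In particular $g_*$ is uniformly continuous. We consider operators
\[
L=i\pa_t+\pa_jg^{jk}\pa_k+Z^j\pa_j
\]
acting on vector valued functions on $[0,T]\times\R^d$. The coefficients are smooth with bounded derivatives, $g$ is real and symmetric, and the matrices $Z^j$ are skew-Hermitian.

\begin{defn}
Let $\beta>0$ and $W\geq0$ be functions of $(t,x)$. The triple $(L,\beta,W)$ is \emph{$\delta$-admissible} if
\begin{gather}
T\leq\delta,\qquad\|g-g_*\|_{L^\infty}\leq\delta,\qquad\|P_{<N}Z\|_{L^\infty}\leq\delta(N+T^{-1/2})\quad\text{for all }N,\label{H1}\\
|\pa^2g|+|\pa_tg|+|\pa Z|\les\beta^2,\label{H2}\\
|\pa g-\pa g_*|\les W,\qquad|Z|\les W_*+W+\jx^{1-d}*\omega,\label{H3}
\end{gather}
and $W_*+W(t)$ is a gradient majorant of $g(t)$. The implicit constants and the size of the matrices are regarded as fixed.
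\end{defn}

Given such a triple and $u\in\bigcap_kC^1_tH^k$, we set
\[
\alpha_N=\sup_y\|\beta^yu_N\|_{L^2},\qquad w_N^2=N\sup_y\int W^y|u_N|^2,\qquad E=\sum_N\alpha_N+\|\beta^{-1}Lu\|_{L^2},
\]
and
\[
\|u\|_S^2=\sum_N(\|u_N\|_{X_N}^2+w_N^2)+E^2,\qquad \sigma_N(u)^2=\sum_{M\approx N}(\|u_M\|_{X_M}^2+w_M^2+\alpha_ME).
\]
Thus $\sum_N\sigma_N^2\les\|u\|_S^2$. The main result of this section is the following.

\begin{prop}[Local energy decay]\label{p:led}
Assume that $F_*$ is nontrapping and that $\delta$ is small enough. Then for every $\delta$-admissible triple,
\begin{equation}\label{led}
\sum_N\|u_N\|_{X_N}^2\les\|u(0)\|_{L^2}^2+\sum_Nw_N^2+E^2 .
\end{equation}
\end{prop}

\subsection{The frequency localized mass identity}
Let $\theta\in C_c^\infty(\{\frac14\leq|\xi|\leq4\})$ be real. For $N=1$ we also allow $\theta=\varphi$. All that follows applies to any real $\theta\in C_c^\infty(\R^d\setminus0)$ if the range $M\approx N$ is widened accordingly.

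Let $K_N$ be the kernel of $\theta(D/N)$, and set $v=\theta(D/N)u$ and $\tilde u=\sum_{M\approx N}u_M$. For an array $\Gamma=(\Gamma_l^{jk})$ of real functions define
\[
\CC_N(\Gamma)=\int\!\!\int_0^1y^l\pa_jK_N(y)\,\Gamma_l^{jk}(x-\tau y)\,\pa_k\tilde u(x-y)\,d\tau\,dy+\Gamma_j^{jk}\pa_kv .
\]

\begin{lemma}\label{l:comm}
We have $Lv=\CC_N(\pa g)+R_N$, where
\[
|\CC_N(\Gamma)|\les N\LL(|\Gamma|,|\tilde u|),\qquad |R_N|\les\TT|Lu|+\sum_M\LL(\beta^2,|u_M|).
\]
If $\Gamma\in C_c^\infty(\R^d)$, then at each time
\begin{equation}\label{symbol}
\big\|\CC_N(\Gamma)+iN\,\Gamma_l^{jk}\,(\xi_j\xi_k\pa_{\xi_l}\theta)(D/N)u\big\|_{L^2_x}\leq C_\Gamma\|\tilde u\|_{L^2_x}.
\end{equation}
\end{lemma}

\begin{proof}
Write $Lv=\theta(D/N)Lu+\sum_M[L,\theta(D/N)]u_M$. The contribution of the metric for $M\approx N$ is
\[
\pa_j\int K_N(x-x')\big(g^{jk}(x)-g^{jk}(x')\big)\pa_k\tilde u(x')\,dx'=\CC_N(\pa g).
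\]
The kernels $y^l\pa_jK_N$ are bounded in $L^1$, which gives the bound for $\CC_N$. In the same way, the contribution of $Z$ for $M\approx N$ is $O(\LL(|\pa Z|,|u_M|))$.

If $M\not\approx N$, then $\theta(D/N)u_M=0$, and only frequencies $\gtrsim\max(M,N)$ of $g$ and $Z$ contribute. These terms are bounded by
\[
\frac{MN}{\max(M,N)^2}\LL(|\pa^2g|,|u_M|)+\frac M{\max(M,N)}\LL(|\pa Z|,|u_M|).
\]
The bound for $R_N$ now follows from \eqref{H2}.

For \eqref{symbol}, replace $\Gamma(x-\tau y)$ by $\Gamma(x)$. The error gains a factor $N^{-1}$. The Fourier transform of $y^l\pa_jK_N$ is $-\pa_{\xi_l}(\xi_j\theta(\xi/N))$, and the term in which $\xi_j$ is differentiated cancels $\Gamma_j^{jk}\pa_kv$.
\end{proof}

Define the flux and the source of mass by
\[
\JJ^j=2g^{jk}\Im(\bar v\cdot\pa_kv)-i\bar v\cdot(P_{<N}Z^j)v,\qquad \GG=\pa_t|v|^2+\pa_j\JJ^j .
\]
The matrices $iZ^j$ are Hermitian, and $N|Z-P_{<N}Z|+|\pa P_{<N}Z|\les\TT(\beta^2)$. Hence
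\[
\GG=2\Im(\bar v\cdot Lv)+O\big(\TT(\beta^2)\,|v|\,\TT|v|\big).
\]
Lemma~\ref{l:comm}, \eqref{H3}, \eqref{Y} and the Cauchy--Schwarz inequality give, for any time independent $\Gamma$,
\begin{equation}\label{source}
\|\GG-2\Im(\bar v\cdot\CC_N(\Gamma))\|_{L^1}\les\sum_{M\approx N}\big(w_M^2+\alpha_ME+\|\pa g_*-\Gamma\|_\YY\|u_M\|_{X_M}^2\big).
\end{equation}
With $\Gamma=0$ the same estimates yield
\begin{equation}\label{source0}
\|\GG\|_{L^1}+\sup_y\int|v^y||Lv|\les\sigma_N^2 .
\end{equation}

Fix a small $\kappa>0$, depending on the ellipticity of $g_*$. We call $\theta$ \emph{narrow} if it is supported in a ball $B_\kappa(\xi_0)$ with $\frac12\leq|\xi_0|\leq2$. For $N\geq2$, $u_N$ is the sum of the functions $\theta(D/N)u$ over a fixed finite set of narrow $\theta$. Let $\theta$ be narrow, and let $e$ be a unit vector within angle $\kappa$ of $\xi_0$. If $N\geq T^{-1/2}$ and $\delta$ is small, then by \eqref{H1}
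\begin{equation}\label{flux}
\JJ\cdot e\geq cN|v|^2-CN^{-1}|(D-N\xi_0)v|^2,\qquad |(D-N\xi_0)v|\leq C\kappa N\,\TT|v|,
\end{equation}
with $c,C$ independent of $\kappa$.

\begin{lemma}\label{l:slab}
If $\theta$ is narrow, then $\|v\|_{X_N}^2\les\|v(0)\|_{L^2}^2+\|\GG\|_{L^1}$.
\end{lemma}

\begin{proof}
The $L^\infty L^2$ bound is immediate, and by \eqref{lowN} we may assume that $N\geq T^{-1/2}$. Integrating $\GG$ over the half-space $\{x\cdot e>\tau\}$ bounds $\int_0^T\!\int_{x\cdot e=\tau}\JJ\cdot e$. Insert \eqref{flux} and take the supremum in $\tau$. Since $\kappa$ is small, the negative term is absorbed. We obtain the desired bound for $N\sup_\tau\int_0^T\!\int_{x\cdot e=\tau}|v|^2$, which controls the local energy.
\end{proof}

\subsection{Proof of Proposition~\ref{p:led}}
Suppose that the proposition is false. Then there is a sequence of $\delta$-admissible triples with $\delta\to0$, and of functions $u$, such that
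\begin{equation}\label{contra}
\sum_N\|u_N\|_{X_N}^2=1,\qquad \|u(0)\|_{L^2}^2+\sum_Nw_N^2+E^2\to0 .
\end{equation}
We omit the index of the sequence. Note that $T\to0$. Since $\|\beta u\|_{L^2}\leq E$, the mass identity for $u$ gives
\begin{equation}\label{mass0}
\|u\|_{L^\infty L^2}^2\les\|u(0)\|_{L^2}^2+E^2\to0 .
\end{equation}

\emph{Step 1: The defect measure.} For $a\in C_c^\infty(\R^d\times(\R^d\setminus0))$ consider the quantities $\sum_NN\int_0^T\langle a(x,D/N)u,u\rangle\,dt$. They are bounded, by \eqref{contra}. The errors in the symbolic calculus and in the sharp G\aa rding inequality gain a factor $N^{-1}$, so they contribute $O(T)$ in total. Hence along a subsequence there is a Radon measure $\mm\geq0$ on $\R^d\times(\R^d\setminus0)$ such that
\begin{equation}\label{defect}
\sum_NN\int\chi\,\theta_1(D/N)u\cdot\overline{\theta_2(D/N)u}\ \longrightarrow\ \int\chi(x)\theta_1(\xi)\overline{\theta_2(\xi)}\,d\mm
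\end{equation}
for all $\chi\in C_c(\R^d)$ and $\theta_1,\theta_2\in C_c^\infty(\R^d\setminus0)$.

Let $\mm_0(\Omega)=\mm(\Omega\times\{1\leq|\xi|<2\})$. By \eqref{contra}, $\mm_0(B_r)\les r$ for all balls. In particular $\pa g_*\in L^1(\mm_0)$. Shifting $N$ in \eqref{defect} shows that $\mm(\Omega\times2\Xi)=\frac12\mm(\Omega\times\Xi)$. So for compact $\Xi$ the measure $\mm(\cdot\times\Xi)$ is dominated by a multiple of $\mm_0$.

\emph{Step 2: Invariance.} Let $\chi\in C_b^\infty(\R^d)$, and write $\JJ_N,\GG_N$ for the flux and source of $\theta(D/N)u$. Integrate $\chi\GG_N$ and sum in $N$. The terms at $t=0$ and $t=T$ tend to zero by \eqref{mass0}. Use \eqref{source} with $\Gamma\in C_c^\infty$, then \eqref{symbol} and \eqref{defect}, and finally let $\Gamma\to\pa g_*$ in $\YY$. This gives
\begin{equation}\label{limit}
\sum_N\int\pa\chi\cdot\JJ_N\ \longrightarrow\ \int\chi\,\pa_lg_*^{jk}\xi_j\xi_k\,\pa_{\xi_l}(\theta^2)\,d\mm .
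\end{equation}
The terms with $N<T^{-1/2}$ contribute $O(T^{1/2})$ to the left side. If $\chi$ has compact support, then by \eqref{H1} and \eqref{defect} the left side also converges to $\int2g_*^{jk}\xi_k\,\pa_j\chi\,\theta^2\,d\mm$.

Let $H_p$ be the Hamilton vector field of $p=g_*^{jk}\xi_j\xi_k$. Linear combinations of the functions $\chi\theta^2$ approximate any test function in $C^1$, with supports in a fixed compact set. We conclude that
\begin{equation}\label{inv}
\int H_pa\,d\mm=0\qquad\text{for all }a\in C_c^\infty(\R^d\times(\R^d\setminus0)).
\end{equation}

\emph{Step 3: The measure $\mm_0$ is finite.} Let $\theta$ be narrow and let $e$ be as in \eqref{flux}. Take $\chi=\chi(x\cdot e)$ with $\chi'=\zeta^2$ and $\zeta\in C_c^\infty(\R)$. On $v$, the operator $D-N\xi_0$ acts as a multiplier of size $O(\kappa N)$ whose commutator with $\zeta$ is bounded on $L^2$ uniformly in $N$. Thus
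\[
\|\zeta(D-N\xi_0)v\|_{L^2_x}\leq C\kappa N\|\zeta v\|_{L^2_x}+C_\zeta\|v\|_{L^2_x}.
\]
Now \eqref{flux}, \eqref{defect} and \eqref{limit} give
\begin{equation}\label{half}
\int\zeta^2\theta^2\,d\mm\les\int|\chi||\pa g_*|\,d\mm_0 .
\end{equation}

Set $\tau(R)=\int_{|x|\geq R}|\pa g_*|\,d\mm_0$. Given $x_0$, we can choose $e$ within angle $\kappa$ of $\xi_0$ so that $|x_0\cdot e|\geq4c_1|x_0|$, where $c_1>0$ depends only on $\kappa$. For $r\leq c_1|x_0|$ take $\zeta^2\leq r^{-1}$, supported in $|(x-x_0)\cdot e|\leq2r$ and equal to $r^{-1}$ for $|(x-x_0)\cdot e|\leq r$. Let $\chi$ be its primitive which vanishes at the origin. Then $|\chi|\leq4$, and $\chi$ is supported in $|x|\geq c_1|x_0|$. Summing \eqref{half} over finitely many $\theta$, we get
\[
\mm_0(B_r(x_0))\les r\,\tau(c_1|x_0|),\qquad r\leq c_1|x_0| .
\]
Each dyadic annulus is covered by boundedly many such balls. It follows that $\mm_0(B_r\cap\{|x|\geq R\})\les r\,\tau(c_1R)$ for every ball $B_r$. Hence
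\[
\tau(R)\les\|1_{|x|\geq R}\,\pa g_*\|_\YY\ \tau(c_1R).
\]
The first factor on the right tends to zero as $R\to\infty$, because $\pa g_*\in\YY_0$. Iterating, we find $\tau(R)=O(R^{-2})$. So the annulus $R\leq|x|\leq2R$ has measure $O(R^{-1})$, and $\mm_0$ is finite.

\emph{Step 4: The measure vanishes.} Let $0\leq\psi\in C_c^\infty(0,\infty)$, and let $p^\mu$ be the smooth symbol defined by $g_*^\mu$. By Proposition~\ref{p:data}c), $H_pp^\mu\to0$ in $L^1_{loc}(\mm)$. Testing \eqref{inv} with $a\psi(p^\mu)$, we see that $\psi(p)\mm$ also satisfies \eqref{inv}. This measure is finite by Step 3, and $H_p$ is integrable against it. If it is nonzero, normalize it to a probability measure $\mm'$.

The superposition principle \cite[Theorem 3.4]{AC} has the following special case. If $b$ is a Borel vector field, $\mm'$ is a probability measure, $b\in L^1(\mm')$ and $\operatorname{div}(b\mm')=0$, then there is a probability measure on the absolutely continuous integral curves of $b$ on $[0,1]$ whose marginal at every time is $\mm'$.

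We apply this to $b=H_p$. Conditioning on the starting point and concatenating, we obtain such a measure $\Pi$ on curves defined on $[0,\infty)$. Almost all of them are geodesics. By nontrapping and dominated convergence,
\[
\mm'(\{|x|\leq R\})=\Pi(\{|x(t)|\leq R\})\to0\qquad\text{as }t\to\infty
\]
for every $R$. This is impossible. As $\psi$ was arbitrary, $\mm=0$.

\emph{Step 5: Conclusion.} Since $\mm=0$, \eqref{symbol} and \eqref{defect} give $\sum_N\int|\theta(D/N)u||\CC_N(\Gamma)|\to0$ for each $\Gamma\in C_c^\infty$. By \eqref{source}, $\sum_N\|\GG_N\|_{L^1}\to0$. Lemma~\ref{l:slab} then gives $\sum_{N\geq2}\|u_N\|_{X_N}^2\to0$. The term $N=1$ tends to zero by \eqref{lowN} and \eqref{mass0}. This contradicts \eqref{contra}. \qed

\section{Bilinear estimates}\label{s:bil}

\begin{prop}\label{p:bil}
Let $\delta$ be small. Let $u,u'$ be functions associated with two possibly different $\delta$-admissible triples on $[0,T]$. Then for $M\leq N$,
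\begin{equation}\label{bil}
\sup_y\big\||u_N|\,|u'_M|^y\big\|_{L^2}\les M^{s_d}(M/N)^{1/2}\sigma_N(u)\sigma_M(u').
\end{equation}
\end{prop}

For $N\leq T^{-1/2}$ this follows from Bernstein's inequality, since $T^{1/2}M^{d/2}\leq M^{s_d}M/N$. We therefore assume that $N\geq T^{-1/2}\geq\delta^{-1/2}$.

\subsection{Separated frequencies}
Let $M\leq\kappa N$. Replace $u_N$ by a narrow piece $v$, take $e=\xi_0/|\xi_0|$, and let $v'=u_M'$. By \eqref{H1}, the flux of $v'$ satisfies $|\JJ'|\les M|v'|\TT|v'|+\delta N|v'|^2$. Differentiating $\iint_{(x-x')\cdot e>\tau}|v(x)|^2|v'(x')|^2$ in time and using \eqref{source0}, we obtain
\[
\int_0^T\!\!\iint_{(x-x')\cdot e=\tau}\big(\JJ(x)|v'(x')|^2-|v(x)|^2\JJ'(x')\big)\cdot e\les\sigma_N(u)^2\sigma_M(u')^2 .
\]
The quantity
\[
\mathcal I=\sup_\tau\int_0^T\!\!\iint_{(x-x')\cdot e=\tau}|v(x)|^2|v'(x')|^2
\]
is finite, and it is unchanged when $v$ or $v'$ is translated. So by \eqref{flux} the supremum in $\tau$ of the left side above is at least $(c-C\kappa-C\delta)N\mathcal I\gtrsim N\mathcal I$. Bernstein's inequality in the hyperplanes orthogonal to $e$ gives $\||v||v'|^y\|_{L^2}^2\les M^{d-1}\mathcal I$. This proves \eqref{bil} for $M\leq\kappa N$.

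\subsection{Comparable frequencies}
The remaining case follows by H\"older's inequality from
\begin{equation}\label{L4}
\|u_N\|_{L^4}^2\les N^{s_d}\sigma_N^2 .
\end{equation}
As above, this is trivial for $N\leq T^{-1/2}$.

\emph{Step 1: The balance laws.} Let $z=u_N$, $\tilde g=P_{<N}g$ and $P=\pa_j\tilde g^{jk}\pa_k$. Set
\[
h=(i\pa_t+P)z=Lz-Z^j\pa_jz-\pa_j\big((g-\tilde g)^{jk}\pa_kz\big).
\]
Let $\ell=1$ if $d\geq3$, and $\ell=\log2N$ if $d=2$. Summing over dyadic annuli, and using the $L^\infty L^2$ bound for $|x|\geq N$, we have $N\int\jx^{1-d}|z^y|^2\les\ell\|z\|_{X_N}^2$. Hence \eqref{source0}, \eqref{H2} and \eqref{H3} give
\begin{equation}\label{errs}
\sup_y\int\big(|h||z^y|+N(W_*+W)|z^y|^2+\beta^2|z^y|^2\big)\les\ell\sigma_N^2 .
\end{equation}

Let $\rho=|z|^2$ and $\mathsf p_k=\Im(\bar z\cdot\pa_kz)$. A direct computation gives
\begin{align*}
\pa_t\rho&=-2\pa_j(\tilde g^{jk}\mathsf p_k)+2\Im(\bar z\cdot h),\\
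\pa_t\mathsf p_k&=\tfrac12\pa_kP\rho-2\pa_j\Re(\tilde g^{jl}\pa_l\bar z\cdot\pa_kz)-\pa_k\tilde g^{jl}\pa_j\bar z\cdot\pa_lz+2\Re(\bar h\cdot\pa_kz)-\pa_k\Re(\bar z\cdot h).
\end{align*}
Raise indices with $\tilde g$, and set $\mathsf S^{jk}=\Re(\pa^j\bar z\cdot\pa^kz)$ and $Q=\pa_j\pa_k(\tilde g^{jk}\rho)$. We have $|\pa_t\tilde g|\les\TT(\beta^2)$ and $|\pa^{j+1}\tilde g|\les N^j\min(N,\TT(W_*+W))$. So by \eqref{errs},
\[
\pa_t\rho=-2\pa_j\mathsf p^j+r_0,\qquad \pa_t\mathsf p^j=\pa_k\big(\tfrac12\tilde g^{jk}Q-2\mathsf S^{jk}+r_1^{jk}\big)+r_2^j,
\]
where $\|r_0\|_{L^1}+\|r_1\|_{L^1}+N^{-1}\|r_2\|_{L^1}\les\ell\sigma_N^2$.

\emph{Step 2: The interaction functional.} Let $a(x)=(N^{-2}+|x|^2)^{1/2}$, and denote its derivatives by subscripts. Then $a$ is convex, $|a_j|\leq1$, and $|a_{jk}|\les\min(N,|x|^{-1})$. The functional $I=\iint a_j(x-y)\mathsf p^j(x)\rho(y)$ is $O(N\sigma_N^4)$. Up to terms whose $L^1_t$ norm is $O(N\ell\sigma_N^4)$,
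\[
\frac{dI}{dt}=2\iint a_{jk}\big(\mathsf S^{jk}(x)\rho(y)-\mathsf p^j(x)\mathsf p^k(y)\big)-\frac12\iint a_{jk}\,\tilde g^{jk}(x)Q(x)\rho(y).
\]
For every $\xi\in\R^d$ we have $(\mathsf p^j\xi_j)^2\leq\rho\,\mathsf S^{jk}\xi_j\xi_k$. After symmetrization in $x$ and $y$, this shows that the first integral is nonnegative.

In the second integral we replace $\tilde g(x)$ by $\tilde g(y)$. The function $\tilde W=\TT(W_*+W)$ is a gradient majorant of $\tilde g$, so
\[
|a_{jk}(x-y)||\tilde g(x)-\tilde g(y)|\les\tilde W(x)+\tilde W(y).
\]
Also $|Q|\les N^2(\TT|z|)^2$. By \eqref{errs}, the error is again $O(N\ell\sigma_N^4)$.

The resulting term is a positive multiple of $\int(-\hat a)|\hat Q|^2\,d\xi$. From the formula $a=c\int_0^\infty(1-e^{-\tau a^2})\tau^{-3/2}d\tau$ we find, for $\xi\neq0$,
\[
-\hat a(\xi)=c'\int_0^\infty e^{-\tau/N^2}e^{-|\xi|^2/4\tau}\tau^{-\frac{d+3}2}\,d\tau .
\]
This is $\gtrsim|\xi|^{-d-1}$ on the support of $\hat Q$, where $|\xi|\les N$. We have proved that
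\begin{equation}\label{Q}
\|Q\|_{L^2\dot H^{-(d+1)/2}}^2\les N\ell\sigma_N^4 .
\end{equation}

\emph{Step 3: From $Q$ to $\rho$.} The metric $g_*$ is uniformly continuous, and $\|\tilde g-g_*\|_{L^\infty}$ tends to zero with $\delta$. By freezing coefficients, there is $K_0$ such that for $K\geq K_0$ we can solve, at each time,
\[
(K^2-\tilde g^{jk}\pa_j\pa_k)\zeta=\rho,\qquad K^2\|\zeta\|_{L^2_x}+\|\pa^2\zeta\|_{L^2_x}\les\|\rho\|_{L^2_x}.
\]
Then $\|\rho\|_{L^2_x}^2=K^2\langle\rho,\zeta\rangle-\langle Q,\zeta\rangle$. Splitting $\zeta$ at frequency $RK$ gives
\[
K^2|\langle\rho,\zeta\rangle|\les(RK)^{d/2}\|\rho\|_{L^1_x}\|\rho\|_{L^2_x}+R^{-2}\|\rho\|_{L^2_x}^2 .
\]
With $R$ a large constant we conclude that
\[
\|\rho\|_{L^2_x}\les K^{d/2}\|\rho\|_{L^1_x}+K^{\gamma-2}\|Q\|_{\dot H^{-\gamma}},\qquad0\leq\gamma\leq2 .
\]
For $d\geq3$ take $\gamma=2$ and $K=K_0$. Then \eqref{Q} gives $\|\rho\|_{L^2}\les N^{\frac{d-3}2}N^{\frac12}\sigma_N^2$. For $d=2$ take $\gamma=\frac32$ and $K=K_0N^{1/3}$, which gives $\|\rho\|_{L^2}\les N^{1/3}\ell^{1/2}\sigma_N^2$. In both cases \eqref{L4} follows. \qed

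\section{Uniform bounds in the good gauge}\label{s:unif}

Fix $\delta$ as in Propositions~\ref{p:led} and \ref{p:bil}. We next choose $\ep$ small, then $\mu_0$ and $\eta$ as in Section~\ref{ss:reg}, and finally $T$ small. Let $F_0\in\UU$. Let $F^\mu$ be the solutions with data $G^\mu\circ\Phi^{\mu_0}$, where $G^\mu$ is given by \eqref{Gmu}. We place them in the gauge of Proposition~\ref{p:family}, starting from the frame of $F_*^{\mu_0}$.

\subsection{The setup}
Let $n=3d+3$. Our unknown is the vector
\[
u^\mu=(\det g)^{1/4}\Big((\mu^{2-k}\nabla^kU^\mu)_{0\leq k\leq2n},\ (\mu^{-k}\nabla^k\la^\mu)_{n\leq k\leq2n}\Big),
\]
where tensors are written in the orthonormal frame $(g^{-1/2})^{jk}\pa_k$. In this frame $\nabla_k=\pa_k+\Omega_k$, where $\Omega_k$ is skew-Hermitian and $\Omega_k-iA_k$ is linear in $\pa g$ with coefficients smooth in $g$. We set
\[
L^\mu=i\pa_t+\pa_jg^{jk}\pa_k+Z^j\pa_j,\qquad Z^j=2g^{jk}\Omega_k-iV^j .
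\]

The base solution $F^{\mu_0}$ does not depend on $F_0$, and it exists on $[0,T]$ if $T$ is small. Let
\[
b_*=q_{\mu_0}+\phi_{\mu_0}*\sum_{j\leq d+1,\ k\leq n}\int_0^T|\pa^j\pa_t\nabla^k\la^{\mu_0}|\,dt .
\]
The sum has $L^2_x$ norm at most $C_0T$. For small $T$, Proposition~\ref{p:data}b) and the Sobolev embedding give
\begin{equation}\label{base1}
|\nabla^k\la^{\mu_0}|\les\mu_0^kb_*\quad(k\leq n),\qquad\|b_*\|_{L^\infty}\les\ep\mu_0,\qquad\|b_*^2\|_\YY\les\ep^2\mu_0,\qquad \|b_*\|_{L^2_x}\leq C_0 .
\end{equation}
By \eqref{basic} and \eqref{gauge}, the derivatives of order $j<n$ of $\pa_tg^{\mu_0}$ and $\pa_tA^{\mu_0}$ are at most $C_0b_*^2$. So for small $T$,
\begin{equation}\label{base2}
\mu_0|\pa^j(g^{\mu_0}-g_*^{\mu_0})|+|\pa^j(A^{\mu_0}-A_*^{\mu_0})|\leq\mu_0^{j-1}b_*^2,\qquad j<n .
\end{equation}
Define $\beta_*>0$ by
\[
\beta_*^2=\jx^{-2}+|\pa g_*^{\mu_0}|^2+|\pa^2g_*^{\mu_0}|+|A_*^{\mu_0}|^2+|\pa A_*^{\mu_0}|,
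\]
so that $\|\beta_*^2\|_{\YY\cap L^\infty}\leq C_0$. Finally, let
\begin{gather*}
b_\mu=\phi_\mu*\sum_{k\leq n+d+3}\mu^{2-k}|\nabla^kU^\mu|,\qquad \bar b_\mu=b_*+\int_{\mu_0}^\mu b_\nu\dnu,\qquad\beta_\mu=\beta_*+\bar b_\mu+b_\mu,\\
W_\mu=W_0+\int_{\mu_0}^\mu\nu^{-1}\bar b_\nu b_\nu\dnu,\qquad W_0=|\pa g_*^{\mu_0}-\pa g_*|+\mu_0^{-1}b_*^2+\ep W_* .
\end{gather*}
The functions $b_\mu$ and $\bar b_\mu$ are $\mu$-slow, and $\|W_0\|_\YY\les\ep$. The quantities $\|u^\mu\|_S$ and $\sigma_N(u^\mu)$ are those of the triple $(L^\mu,\beta_\mu,W_\mu)$.

\begin{prop}\label{p:unif}
All the solutions $F^\mu$, $\mu\geq\mu_0$, exist on $[0,T]$. If $F_0\in\DD_\Lambda^s$ with $s_d\leq s\leq d$, then
\begin{equation}\label{unif}
\|u^\mu\|_S\les c_\mu^s\mu^{-s},
\end{equation}
where for $s>s_d$ the constant may depend on $\mu_0$.
\end{prop}

We prove this by a bootstrap argument. Fix $\bar\mu<\infty$ and set $\tilde c_\mu=\ep^{-1/2}c_\mu$, so that
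\[
\tilde c_\mu^2+\int_{\mu_0}^\infty\tilde c_\nu^2\dnu\les\ep .
\]
Assume that the solutions with $\mu\leq\bar\mu$ exist on $[0,T']\subset[0,T]$ with $\la$ bounded, and that on this interval
\begin{equation}\label{boot}
\|u^\mu\|_S\leq\tilde c_\mu\mu^{-s_d},\qquad\mu_0\leq\mu\leq\bar\mu .
\end{equation}

\subsection{Bounds for the coefficients}
The next two lemmas use only the consequence $\|u^\mu\|_{L^\infty L^2}\les\tilde c_\mu\mu^{-s_d}$ of \eqref{boot}.

\begin{lemma}\label{l:pt}
We have $\|g^\mu-g_*\|_{L^\infty}\les\ep$, and
\begin{gather}
\|b_\mu\|_{L^\infty L^2}\les\tilde c_\mu\mu^{-s_d},\qquad\|b_\mu\|_{L^\infty}+\|\bar b_\mu\|_{L^\infty}\les\tilde c_\mu\mu,\label{pt0}\\
|\nabla^kU^\mu|\les\mu^{k-2}b_\mu\quad(k\leq n+2),\qquad|\nabla^k\la^\mu|\les\mu_0^kb_*+\int_{\mu_0}^\mu\nu^kb_\nu\dnu\quad(k\leq n).\label{pt1}
\end{gather}
Moreover $|\dot B|\les\bar b_\mu b_\mu$, and for $j<n$,
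\begin{gather}
\mu|\pa^j\dot g|+|\pa^j\dot A|+|\pa^j\dot V|\les\mu^{j-1}\bar b_\mu b_\mu,\label{pt2}\\
\mu|\pa^jg|+|\pa^jA|+|\pa^jV|\les\mu^{j+1}.\label{pt3}
\end{gather}
\end{lemma}

\begin{proof}
We argue by continuity in $\mu$. Suppose that $\frac12g_*\leq g^\nu\leq2g_*$ and $|\nabla^k\la^\nu|\leq\nu^{k+1}$ for $k\leq n$ and $\nu\leq\mu$. At $\nu=\mu_0$ this holds with room to spare. Young's inequality gives \eqref{pt0}.

For any tensor $h$, Kato's inequality $|\pa|h||\les|\nabla h|$ and $d+1$ applications of the first order Sobolev inequality on balls of radius $\mu^{-1}$ give
\begin{equation}\label{sob}
|h|\les\sum_{j\leq d+1}\mu^{-j}\phi_\mu*|\nabla^jh| .
\end{equation}
This proves the first bound in \eqref{pt1}. By \eqref{eq-dot}, $|\nu\pa_\nu\nabla^k\la^\nu|\les\nu^kb_\nu$, and integration proves the second. In particular $|\nabla^k\la^\mu|\les\mu^k\bar b_\mu\les\ep^{1/2}\mu^{k+1}$. Also $|\dot g|\les\tilde c_\mu^2$, so $\|g^\mu-g_*\|_{L^\infty}\les\ep$. Both assumptions are improved.

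By \eqref{var1} and \eqref{var2}, the bound \eqref{pt2} holds with $\nabla$ in place of $\pa$. We pass to $\pa$ by induction on $j$. If $|\pa^ig|\les\mu^i$ for $i<j$, then
\[
|\pa^j\dot g|\les\mu^{-2}\bar b_\mu b_\mu(\mu^j+|\pa^jg|)\les\tilde c_\mu^2(\mu^j+|\pa^jg|).
\]
Gronwall's inequality, Proposition~\ref{p:data}a) and \eqref{base2} give $|\pa^jg|\les\mu^j$. This yields \eqref{pt2}, and \eqref{pt3} follows by integration. The bound for $\dot B$ follows from \eqref{var2} and $|V|\les\mu$.
\end{proof}

\begin{lemma}\label{l:adm}
The triples $(L^\mu,\beta_\mu,W_\mu)$ are $\delta$-admissible on $[0,T']$, and
\begin{equation}\label{Lu}
|L^\mu u^\mu|\les\beta_\mu^2(|u^\mu|+r_\mu),\qquad r_\mu=\Big(\frac{\mu_0}\mu\Big)^{d+1}b_*+\int_{\mu_0}^\mu\Big(\frac\nu\mu\Big)^{d+1}b_\nu\dnu .
\end{equation}
\end{lemma}

\begin{proof}
Integrate the bounds of Lemma~\ref{l:pt}, starting from \eqref{base2}. Since $\bar b_\nu\les\nu$ and $\int_{\mu_0}^\mu\bar b_\nu b_\nu\frac{d\nu}\nu\leq\bar b_\mu^2$, we obtain
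\begin{equation}\label{coef}
|\pa g|^2+|A|^2+|V|^2+|\pa^2g|+|\pa A|+|\pa V|+|B|+|\pa_tg|\les(\beta_*+\bar b_\mu)^2 .
\end{equation}
For $\pa_tg$ we used \eqref{basic}. This proves \eqref{H2}. The same integration, with \eqref{maj} and Proposition~\ref{p:data}, proves \eqref{H3} and the gradient majorant property. The term $\ep W_*$ in $W_0$ accounts for the passage to the inverse metric. Next, $|Z|\les\beta_*+\bar b_\mu$, so by \eqref{pt0}
\[
\|P_{<N}Z\|_{L^\infty}\les C_0+\int_{\mu_0}^\mu\tilde c_\nu\min(\nu,N^{d/2}\nu^{-s_d})\dnu\les C_0+\ep^{1/2}N .
\]
This gives \eqref{H1} if $\ep$ and then $T$ are small.

After conjugation by $(\det g)^{1/4}$, the operator $iD_t+\Delta_g$ differs from $L^\mu$ by a matrix potential which is bounded by the left side of \eqref{coef}. It remains to bound the cubic terms in \eqref{eq-la} and \eqref{eq-U}. In each of them $a+b+c=k\leq2n$, so at most one factor carries more than $n$ derivatives.

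In \eqref{eq-U} we bound that factor by $|u^\mu|$, or the factor $\nabla^cU$ if there is none. We bound the other two by \eqref{pt1}. The powers of $\mu$ cancel, and we get $\beta_\mu^2|u^\mu|$.

In \eqref{eq-la}, let $c$ be the largest index. If $c\geq n$ we argue in the same way. Otherwise $d+1\leq k/3\leq c<n$, and $\mu^{-c}|\nabla^c\la^\mu|\les r_\mu$ by \eqref{pt1}.
\end{proof}

\subsection{Multilinear estimates}

\begin{lemma}\label{l:multi}
Let $u$ be a function associated with any $\delta$-admissible triple on $[0,T']$. For $\mu_0\leq\mu\leq\bar\mu$ we have
\begin{equation}\label{multi}
\Big(\sum_N\sup_y\|\beta_\mu^yu_N\|_{L^2}\Big)^2+\sum_NN\sup_y\int W_\mu^y|u_N|^2\les\ep\|u\|_S^2 .
\end{equation}
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{tail}
b_\nu\les\sum_M\min\big(1,(\nu/M)^d\big)\,\TT|u_M^\nu| .
\end{equation}
Rescale to $\nu=1$. Let $v$ be a component of $u^\nu$ which comes from $\nabla^kU$ with $k\leq n+d+3=2n-2d$. Expressing ordinary derivatives through covariant ones, we have $(1-\Delta)^dv=\mathsf Cu^\nu$. By \eqref{pt3}, $|\pa^j\mathsf C|\les1$ for $j\leq d$. Thus $v=\sum_M\mathsf K*(\mathsf Cu_M^\nu)$, where the kernel $\mathsf K$ of $(1-\Delta)^{-d}$ lies in $W^{d,1}$. For $M>1$, write $u_M^\nu$ as $M^{-d}$ times a sum of $d$-th derivatives of functions bounded by $\TT|u_M^\nu|$, and integrate by parts. This proves \eqref{tail}.

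Now apply Proposition~\ref{p:bil} to $u_N$ and $u_M^\nu$, use $\sigma_M(u^\nu)\les\tilde c_\nu\nu^{-s_d}$, and sum in $M$. Since $s_d+\frac12<d$, the terms with $M$ comparable to $\min(N,\nu)$ dominate. We obtain
\begin{equation}\label{bu}
\sup_y\|b_\nu^yu_N\|_{L^2}\les\tilde c_\nu\min\big((\nu/N)^{1/2},(N/\nu)^{s_d}\big)\sigma_N(u).
\end{equation}
For the time independent terms, \eqref{Y} and \eqref{base1} give
\[
\|b_*^yu_N\|_{L^2}\les\ep(\mu_0/N)^{1/2}\sigma_N(u),\qquad\|(\beta_*+b_*)^yu_N\|_{L^2}\leq C_0\min(T,N^{-1})^{1/2}\sigma_N(u).
\]
Therefore $\|\beta_\mu^yu_N\|_{L^2}\leq\gamma_N\sigma_N(u)$, where $\sum\gamma_N^2\les\ep$ by Schur's test if $T$ is small. The Cauchy--Schwarz inequality bounds the first term in \eqref{multi}.

The same estimates show that $\|(b_\nu+\bar b_\nu)^yu_N\|_{L^2}\les\tilde c_\nu(\nu/N)^{1/2}\sigma_N(u)$. Hence
\[
N\int W_\mu^y|u_N|^2\les\Big(\|W_0\|_\YY+\int_{\mu_0}^\mu\tilde c_\nu^2\dnu\Big)\sigma_N(u)^2\les\ep\,\sigma_N(u)^2,
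\]
which bounds the second term.
\end{proof}

\subsection{Proof of Proposition~\ref{p:unif}}
Let $u$ have finite $S$ norm for the triple $(L^\mu,\beta_\mu,W_\mu)$. By Lemma~\ref{l:multi}, $(\sum\alpha_N)^2+\sum w_N^2\les\ep\|u\|_S^2$. For small $\ep$, Proposition~\ref{p:led} therefore gives
\begin{equation}\label{linear}
\|u\|_S\les\|u(0)\|_{L^2}+\|\beta_\mu^{-1}L^\mu u\|_{L^2}.
\end{equation}
We apply this to $u^\mu$ and use \eqref{Lu}. Since $b_\nu\les\TT|u^\nu|$, Lemma~\ref{l:multi} gives
\[
\|\beta_\mu u^\mu\|_{L^2}\les\ep^{1/2}\|u^\mu\|_S,\qquad\|\beta_\mu b_\nu\|_{L^2}\les\ep^{1/2}\|u^\nu\|_S .
\]
By \eqref{base1} and \eqref{pt0}, $\|\beta_\mu b_*\|_{L^2}\leq C_0T^{1/2}\leq\ep\mu_0^{-s_d}$ for small $T$. Thus
\[
\|u^\mu\|_S\les\|u^\mu(0)\|_{L^2}+\ep\mu_0^{-s_d}\Big(\frac{\mu_0}\mu\Big)^{d+1}+\ep^{1/2}\int_{\mu_0}^\mu\Big(\frac\nu\mu\Big)^{d+1}\|u^\nu\|_S\dnu .
\]
The first term is bounded by Lemma~\ref{l:init}. Divide by $c_\mu^s\mu^{-s}$ and take the supremum over $\mu\leq\bar\mu$. Since $s\leq d$ and the envelope varies slowly, the integral is absorbed. This proves \eqref{unif} on $[0,T']$. For $s=s_d$ it improves \eqref{boot} by a factor $O(\ep^{1/2})$.

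It remains to run the continuity argument in $T'$. Under \eqref{boot} we have $|\la^\mu|\leq\bar\mu$, so the solutions with $\mu\leq\bar\mu$ extend to a common longer interval. The $L^\infty L^2$ bound used in Lemmas~\ref{l:pt} and \ref{l:adm} holds for a short additional time, and also near $t=0$. On such intervals $u^\mu$ is bounded in every $C^1_tH^k$, $\beta_\mu$ and $W_\mu-W_0$ are bounded, and \eqref{Lu} holds. Using \eqref{lowN} and its proof for the contribution of $W_0$, we see that $\|u^\mu\|_S$ is finite and continuous in $T'$, uniformly in $\mu\leq\bar\mu$. Its limit as $T'\to0$ is $\les\|u^\mu(0)\|_{L^2}$. Hence \eqref{unif} holds with $T'=T$. As $T$ does not depend on $\bar\mu$, the proof is complete. \qed

\section{The construction of the rough flow}\label{s:limit}

We now prove Theorems~\ref{t:main} and \ref{t:two}. Let $F_0\in\UU\cap\DD_\Lambda^s$ with $s\geq s_d$. Constants may now depend on $\ep$, $\mu_0$, $s$, and a bound for $\|\pa^2F_0\|_{H^s}$.

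\subsection{Convergence}
We claim that
\begin{equation}\label{dotF}
\|\pa^k\dot F^\mu\|_{L^\infty L^2}\les c_\mu^s\mu^{k-2-s},\qquad0\leq k\leq s+3 .
\end{equation}
We have $\dot F=\Re(U\bar m)$. By \eqref{struct} and Lemma~\ref{l:pt}, $|\pa^jm|\les\mu^j$ for $j<n$. So for $s\leq d$ the claim follows from \eqref{unif}.

For $s>d$ we first use \eqref{unif} with exponent $d$. It gives $\|b_\mu\|_{L^\infty}\les\mu^{-d/2}$, and hence $|\la^\mu|+\mu^2|U^\mu|\les1$. Then \eqref{energy} propagates \eqref{init} for $k=0$ and for all $k\geq s+1$. The intermediate bounds for $U^\mu$ follow by interpolation. By \eqref{sob}, $|\nabla^kU^\mu|\les\mu^{k-2-d/2}$ for all $k$. Integrating \eqref{eq-dot} and \eqref{var1}, with induction on the order, we get $|\nabla^j\la^\mu|\les\mu^{j+1}$ and \eqref{pt3} for all $j$. The claim follows as before.

There is an integer $k$ in $(s+2,s+3]$. Applying \eqref{dotF} with this $k$ and with $k=0$ to the Littlewood--Paley pieces, Schur's test gives
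\begin{equation}\label{cauchy}
\|F^{\mu'}-F^\mu\|_{L^\infty H^{s+2}}^2\les\int_\mu^{\mu'}(c_\nu^s)^2\dnu .
\end{equation}
So $F^\mu$ converges to a limit $F$, with $F-F^{\mu_0}\in C([0,T];H^{s+2})$. The metrics converge uniformly, since $|\dot g|\les\tilde c_\mu^2$.

\subsection{The equation and the initial data}
By \eqref{pt0} and \eqref{pt2}, $\|\dot V\|_{L^\infty L^2}\les\mu^{-s_d}$, so $V^\mu$ converges in $C_tL^2$. The vector $J\bH$ is linear in $\pa^2F$, with coefficients which are smooth functions of $\pa F$. The matrices $\pa F^\mu$ stay in a compact set of injective matrices. By dominated convergence we can pass to the limit in $C_tL^2$ in the equation $\pa_tF^\mu=J\bH^\mu+V^\mu\cdot\pa F^\mu$.

At $t=0$ we have $F^\mu(0)=G^\mu\circ\Psi^\mu$. Here $\Psi^\mu$ is the flow of the vector field \eqref{Xmu} for the family \eqref{Gmu}, with $\Psi^{\mu_0}=\Phi^{\mu_0}$. The maps $\Psi^\mu$ are uniformly bi-Lipschitz, because the metrics of $G^\mu$ and $F^\mu(0)$ are both comparable to $I_d$. They converge uniformly, because $|X^\mu|\les\mu^{-1}$. Thus $F(0)$ is a bi-Lipschitz reparametrization of $F_0$.

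Finally, we compose $F$ with the fixed diffeomorphism $(\Phi^{\mu_0})^{-1}$. Since $P_{<\mu_0}F_*-F_0\in H^{s+2}$, this proves (i) and the first part of (ii). If $F_0\in\DD_\Lambda^\infty$, then $F^\mu$ and $V^\mu$ converge in every $C_tH^k$. So $F$ is a regular solution, which completes the proof of (ii).

\subsection{Continuous dependence on the initial data}
Let $F_{0,j}\to F_0$ in $H^{s+2}$. The envelopes converge in $L^2(d\mu/\mu)$. By \eqref{cauchy}, $F_j^\mu\to F_j$ in $C_tH^{s+2}$ as $\mu\to\infty$, uniformly in $j$. For each fixed $\mu$, Proposition~\ref{p:family} gives $F_j^\mu\to F^\mu$ in the same space. This proves (iii).

\subsection{The linearized flow}
Let $U$ be any solution of the equation linearized at $F^\mu$ with smooth data in all $H^k$, and let $u=(\det g)^{1/4}U$. As in Lemma~\ref{l:adm}, $|L^\mu u|\les\beta_\mu^2|u|$, where we use the scalar block of $L^\mu$. By \eqref{linear} and Lemma~\ref{l:multi}, $\|u\|_S\les\|u(0)\|_{L^2}$, with a constant independent of $\mu$ and $F_0$.

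If $F_0\in\DD_\Lambda^\infty$, the coefficients of the linearized equations converge with all spatial derivatives as $\mu\to\infty$. So the $L^\infty L^2$ bound passes to the limit, and by density to all $L^2$ data. This proves (iv), and completes the proof of both theorems. \qed

\section{The linearized flow below scaling}\label{s:sharp}

Here we prove Proposition~\ref{p:sharp}. The mechanism is phase decoherence, as in Christ--Colliander--Tao \cite{CCT}.

Let $F_0\in\iota+C_c^\infty$. Under scaling with $\tau\to0$, its distance to $\iota$ in $H^{s+2}$ is $O(\tau^{d/2-1-s})$, and times are multiplied by $\tau^2$. The metric bounds and the ratio $\|U(t_0)\|_{L^2}/\|U(0)\|_{L^2}$ do not change. So it suffices to make this ratio large for some $F_0\in(\iota+C_c^\infty)\cap\DD_\Lambda^\infty$ and some $t_0$.

For graphs $F=(x,u)$ with $u\in\C$, the flow has the form $\pa_tu=\mathcal N(\pa u)\pa^2u$, and it commutes with phase rotations. A direct computation shows that, with a suitable orientation, it has the helical solutions
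\[
u=\alpha e^{i(x_1-\Omega(\alpha)t)},\qquad\Omega(\alpha)=(1+|\alpha|^2)^{-1/2}.
\]
Fix a small real $\alpha_0\in C_c^\infty$, $\alpha_0\not\equiv0$, and a time $t_0$. For large $R$ and $\vartheta$ near $1$, set
\[
u^{app}=e^{ix_1}\sum_{j=0}^{2d}R^{-j}v_j(t,x/R),\qquad v_0=\vartheta\alpha_0e^{-i\Omega(\vartheta\alpha_0)t}.
\]
Expanding the equation in powers of $R^{-1}$ gives a linear ordinary differential equation in $t$ for each $v_j$, $j\geq1$, with a source determined by the previous terms. We solve these with zero data. The $v_j$ are smooth and supported in $\operatorname{supp}\alpha_0$. On $[0,t_0]$, the function $u^{app}$ is $O(1)$ in every $C^k$ and $O(R^{d/2})$ in every $H^k$. Its error in the equation, and the $\vartheta$ derivative of this error, are $O(R^{-d})$ in every $H^k$.

Take $\vartheta=1$ and $F_0=(x,u^{app}(0))$. As in Proposition~\ref{p:family}, write the exact solution as a normal graph $w$ over the approximate one. As long as $w$ is small in $L^2\cap C^2$, \eqref{energy} gives $\|w\|_{H^k}\les R^{d/2}$ for all $k$. Interpolation gives $\|w\|_{H^k}\les R^{d/8}\|w\|_{L^2}^{3/4}$, and so
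\[
\tfrac d{dt}\|w\|_{L^2}\les\|w\|_{L^2}+R^{d/4}\|w\|_{L^2}^{3/2}+R^{-d},
\]
with constants independent of $R$. For large $R$ it follows that the exact solution exists on $[0,t_0]$ and $\|w\|_{L^2}\les R^{-d}$. Hence $w\to0$ in every $H^k$ as $R\to\infty$.

Consequently the normal part of $(0,\pa_\vartheta u^{app})$ solves the equation linearized at the exact solution, with an error $o(R^{d/2})$ in $L^2$. By \eqref{energy} with $k=0$, it differs by $o(R^{d/2})$ from the linearized solution $U$ with the same initial value. Therefore
\[
\liminf_{R\to\infty}\frac{\|U(t_0)\|_{L^2}}{\|U(0)\|_{L^2}}\geq c\,\frac{\|\alpha_0(1-it_0\alpha_0\Omega'(\alpha_0))\|_{L^2}}{\|\alpha_0\|_{L^2}}\geq c't_0,
\]
where $c,c'>0$ do not depend on $t_0$. Since $t_0$ is arbitrary, the proposition follows. \qed

\end{document}
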